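# The Proportionality Principle without the Lipschitz condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the simplicial volume of every finite-volume locally symmetric space of non-compact type. It equals the Lipschitz simplicial volume if the $\mathbb Q$-rank is at most two, and it vanishes otherwise. In particular, the product of two punctured tori has simplicial volume $6$. The main step is the vanishing of the continuous bounded cohomology of a semisimple Lie group above the dimension of its symmetric space. We also show that, for arbitrary metrics, proportionality can fail even when both simplicial volumes are positive and finite.

## 1. Introduction and outline of the paper

Gromov's simplicial volume $\|M\|$ measures how many singular simplices, counted with real weights, are needed to represent the fundamental class of $M$ [G]. For closed Riemannian manifolds, the Proportionality Principle of Gromov and Thurston says that $\|M\|/\operatorname{Vol}M$ depends only on the universal cover. For open manifolds one must use locally finite cycles, and the principle breaks down: a product of three cusped hyperbolic surfaces has zero simplicial volume [G, p. 59].

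The principle can be restored by allowing only cycles whose simplices are uniformly Lipschitz. After work of Löh–Sauer [LS1] and Strzałkowski [St] under curvature assumptions, Franceschini proved the following.

**Theorem 1.1** ([F]). *If $M$ and $N$ are complete finite-volume Riemannian manifolds with isometric universal covers, then $\|M\|_{\rm Lip}/\operatorname{Vol}M=\|N\|_{\rm Lip}/\operatorname{Vol}N$.*

Unlike $\|M\|$, the number $\|M\|_{\rm Lip}$ depends on the metric. One would therefore like to know when the Lipschitz condition can be dropped. The basic examples are the locally symmetric spaces of non-compact type, for which the known results are as follows.

- In $\mathbb Q$-rank at least three, $\|M\|=0$ [LS1].
- In $\mathbb Q$-rank one, proportionality holds when the cusp groups are amenable [LS2], and for spaces covered by products of real hyperbolic spaces [BKK]. Positivity is known in further cases [KK1, KK2], and is recorded as a conjecture in general in [KK2].
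- In $\mathbb Q$-rank two, I know of no example that has been decided. The product of two punctured tori is mentioned as an open case in [F]. The closest result concerns a different space: Lai and Wan recently proved that the moduli space $\mathcal M_{0,5}$ has positive simplicial volume [LW].

We settle all cases.

**Theorem 1.2** (Main theorem). *Let $M$ be a finite-volume locally symmetric space of non-compact type. Then*
$$\|M\|=\begin{cases}\|M\|_{\rm Lip}>0&\text{if }\operatorname{rk}_{\mathbb Q}M\le 2,\\ 0&\text{if }\operatorname{rk}_{\mathbb Q}M\ge3.\end{cases}$$
*Hence, if $M$ and $N$ are such spaces of $\mathbb Q$-rank at most two with isometric universal covers, then*
$$\frac{\|M\|}{\operatorname{Vol}M}=\frac{\|N\|}{\operatorname{Vol}N}.$$

The second case is the theorem of Löh and Sauer. We include a short proof, which also covers lattices with non-arithmetic factors.

**Corollary 1.3.** *If $S_1,S_2$ are complete hyperbolic surfaces of finite area, then $\|S_1\times S_2\|=6\chi(S_1)\chi(S_2)$.*

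So, for locally symmetric spaces, vanishing is the only obstruction to proportionality. Since Theorem 1.1 needs no curvature hypothesis, one may hope that this holds for all metrics. It does not.

**Theorem 1.4.** *For every $C>0$ there are complete finite-volume Riemannian $6$-manifolds $M,N$ with isometric universal covers such that*
$$0<C\,\frac{\|M\|}{\operatorname{Vol}M}<\frac{\|N\|}{\operatorname{Vol}N}<\infty .$$

To handle non-amenable cusp groups, we prove a general result on continuous bounded cohomology.

**Theorem 1.5.** *Let $G$ be a connected semisimple Lie group with trivial center and no compact factors, and let $X$ be its symmetric space. Then $H^n_{cb}(G;\mathbb R)=0$ for all $n>\dim X$.*

This is the part above the dimension of Monod's conjecture that $H^*_{cb}(G)\to H^*_c(G)$ is an isomorphism [M2, Problem A]. For earlier injectivity results in degrees at most four, see [HO, BSa]. Below the dimension the conjecture is false, as shown by Kupers, Rudenko and Sierra and, independently, by Zhou (see [KRS]).

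Section 2 collects definitions and known results. We prove Theorem 1.5 in Section 3, Theorem 1.2 in Section 4, and the statements on products in Section 5.

## 2. Basic definitions and strategy of the proof

Manifolds are connected and oriented, and coefficients are real. A *fundamental cycle* of $M$ is a locally finite cycle representing its fundamental class. The infimum of the $\ell^1$-norms of fundamental cycles is $\|M\|$. Requiring a common Lipschitz bound on the simplices gives $\|M\|_{\rm Lip}\ge\|M\|$. Both numbers are multiplicative under finite covers. A proper map $M\to M'$ of degree $k$ gives $\|M\|\ge|k|\,\|M'\|$.

A chain is *summable* if its $\ell^1$-norm is finite. The homology of all summable chains, locally finite or not, is $H_*^{\ell^1}$. Together with its seminorm, it depends only on the fundamental group, functorially [L].

For a set $Z$, let $C_k(Z)$ be spanned by the $(k+1)$-tuples of points of $Z$, with the usual boundary. A *cochain on $Z$* is a function on tuples. If $Z$ is a metric space, tuples carry the maximum metric. In a Hadamard manifold, the barycenter of a probability measure is $1$-Lipschitz for the $L^1$-Wasserstein distance [Stu].

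Let $M=\Gamma\backslash X$ be as in Theorem 1.2, with $n=\dim X$ and $G=\operatorname{Isom}(X)^0$. Passing to a finite cover, we assume that $\Gamma<G$ is a product of irreducible lattices. Its $\mathbb Q$-rank is the sum of those of the factors. A cocompact factor counts $0$, a non-cocompact factor of real rank one counts $1$, and all other factors are arithmetic. We use two known facts.

**(A) Reduction theory** ([BS], and [GR] in real rank one). After a further finite cover, $M$ is the interior of a compact manifold $\overline M$. The boundary $\partial\overline X$ of its universal cover has a $\Gamma$-equivariant map to the rational Tits building $\Delta$, and this map is a homotopy equivalence. For a product of lattices, $\Delta$ is the join of the buildings of the factors.

The complex $\Delta$ has dimension $\operatorname{rk}_{\mathbb Q}M-1$ and is $(\operatorname{rk}_{\mathbb Q}M-2)$-connected. Its vertices are proper parabolic subgroups of $G$, permuted by conjugation. Two adjacent vertices intersect in a strictly smaller parabolic subgroup.

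**(B) The proportionality constant.** Let $\mathrm{vol}(x_0,\dots,x_n)$ be the signed volume of the *straight simplex* $t\mapsto\operatorname{bar}(\sum t_i\delta_{x_i})$. Let $v(X)$ be the infimum of the sup norms of the cocycles $\omega=\mathrm{vol}+\delta f$, where $f$ is continuous and $G$-invariant.

Closed quotients $M_0$ of $X$ exist [B]. They satisfy $\|M_0\|=\operatorname{Vol}M_0/v(X)$ [Bu2], and this number is positive [LaS, Bu1]. By Theorem 1.1,
$$0<\|M\|_{\rm Lip}=\operatorname{Vol}M/v(X)<\infty.\tag{2.1}$$

### Strategy of the proof

A bounded $G$-invariant cocycle $\omega$ on $X$ defines a bounded singular cocycle on $M$, by evaluation on the vertices of a lifted simplex. The cocycles in (B) take the value $\operatorname{Vol}M$ on summable Lipschitz fundamental cycles. Up to a boundary, any other summable fundamental cycle differs from these by a summable cycle near infinity. So the key result is the following.

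**Theorem 2.1.** *Suppose $\operatorname{rk}_{\mathbb Q}M\le2$, and let $E\subset M$ be an open collar at infinity. Then every bounded continuous $G$-invariant $n$-cocycle on $X$ vanishes on all summable $n$-cycles of $E$.*

Theorem 1.5 provides bounded primitives for such a cocycle on parabolic subgroups. This suffices in $\mathbb Q$-rank one.

In $\mathbb Q$-rank two it cannot suffice. There $\pi_1(E)\to\Gamma$ is onto, so restriction to $E$ is injective in bounded cohomology by a theorem of Monod and Zhou [MZ, Theorem D]. Instead, we show that the restricted cocycle is a bounded pointwise limit of coboundaries of bounded cochains. For this we cut paths in a tree at random, an idea used for $\mathcal M_{0,5}$ in [LW], and we use the aligned chains of Bucher and Monod [BM].

To prove Theorem 1.5, we first make a cocycle vanish on *thin* tuples, which lie within distance about $R$ of a singular flat and inside its parallel set. The cost is polynomial in $R$. We then subdivide every tuple into boundedly many tuples that are exponentially close to thin ones. The second step is an Archimedean counterpart of Monod's reduction to "flatmates" in buildings [M3].

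## 3. Thin simplices

Let $G$ and $X$ be as in Theorem 1.5, with the Killing metric on $X$. The letter $C$ denotes constants that depend only on $G$ and on the degrees involved. We write $gV$ for the adjoint action on $\mathfrak g$. Each $x\in X$ gives a Cartan involution $\theta_x$ and a Euclidean norm $|\cdot|_x$ on $\mathfrak g$, with
$$|gV|_{gx}=|V|_x,\qquad |V|_x\le e^{d(x,y)}|V|_y,\qquad d(x,e^Vx)\le|V|_x.\tag{3.1}$$

Fix $o\in X$, a maximal flat $e^{\mathfrak a}o$, and its restricted root system $\Phi$. Let $\Psi$ be the set of differences of elements of $\Phi\cup\{0\}$. Let $\mathcal B$ be the finite set of subspaces of $\mathfrak a$ cut out by subsets of $\Psi$; it contains $0$ and $\mathfrak a$. For $\mathfrak b\in\mathcal B$:

$(*)$ *An element $V\in\mathfrak g$ lies in $\mathfrak b$ if and only if $\operatorname{ad}V$ is a real scalar on each weight space of $\mathfrak b$.*

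Indeed, such a $V$ satisfies $\theta_oV=-V$ and commutes with $\mathfrak a$, so it lies in $\mathfrak a$. It is also killed by every element of $\Psi$ that kills $\mathfrak b$.

Let $Y_{\mathfrak b}=\{x:\theta_x=-1\text{ on }\mathfrak b\}$ be the parallel set of $e^{\mathfrak b}o$. It is totally geodesic and has $\mathfrak b$ as a Euclidean factor. The identity component $L_{\mathfrak b}$ of the centralizer of $\mathfrak b$ acts transitively on it. The codimension of $Y_{\mathfrak b}$ is the number of positive roots, with multiplicity, that do not vanish on $\mathfrak b$. These roots span $\mathfrak b^*$, so
$$\dim Y_{\mathfrak b}+\dim\mathfrak b\le\dim X.\tag{3.2}$$

For $\mathfrak c\subset\mathfrak b$ in $\mathcal B$ and a tuple $\sigma=(x_i)$ in $Y_{\mathfrak b}$, put
$$w_{\mathfrak c}(\sigma)=\max_{i,j}d(x_i,e^{\mathfrak c}x_j).$$
This is the diameter of $\sigma$ in the Riemannian factor $Y_{\mathfrak b}/e^{\mathfrak c}$. By linear algebra in $\mathfrak b$,
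$$w_{\mathfrak c\cap\mathfrak c'}\le C_0\max(w_{\mathfrak c},w_{\mathfrak c'}).\tag{3.3}$$

**Definition 3.1.** A tuple in $X$ is *$(\mathfrak b,R)$-thin* if one of its $G$-translates lies in $Y_{\mathfrak b}$ and satisfies $w_{\mathfrak b}\le R$. It is *$R$-thin* if this holds for some $\mathfrak b\in\mathcal B$.

A *Lipschitz cochain* is one that is bounded and Lipschitz, and $\|f\|_{\rm Lip}$ is the sum of its sup norm and its Lipschitz constant. We always take $R\ge1$. A cochain $b$ obtained from $f$ and $R$ is *controlled* if $\|b\|_{\rm Lip}\le(2R)^C\|f\|_{\rm Lip}$.

We will use the prism formula several times. Given a mean $\mu_x$ for each point $x$, set
$$\mu^*f(x_0,\dots,x_k)=f(\mu_{x_0},\dots,\mu_{x_k}),$$
$$h_\mu f(x_0,\dots,x_{k-1})=\sum_j(-1)^jf(x_0,\dots,x_j,\mu_{x_j},\dots,\mu_{x_{k-1}}),$$
where the integrations are nested from left to right. Then
$$\mu^*f-f=\delta h_\mu f+h_\mu\delta f.\tag{3.4}$$

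### Primitives on one parallel set

In the next two lemmas $\mathfrak b\in\mathcal B$ is fixed and $Y=Y_{\mathfrak b}$. All subspaces are members of $\mathcal B$ contained in $\mathfrak b$. All cochains are defined on the whole of $Y$, and are Lipschitz and $L_{\mathfrak b}$-invariant.

**Lemma 3.2.** *Let $f$ have degree $k>\dim Y$. If $\delta f=0$ on $\{w_{\mathfrak c}\le R\}$, then $f=\delta b$ on this set for some controlled $b$.*

*Proof.* Apply (3.4) with $\mu_x$ the image of a fixed invariant mean on $\mathfrak c$ under $t\mapsto e^tx$. This preserves invariance, Lipschitz bounds and $w_{\mathfrak c}$. It reduces us to a cochain $f$ on $Y'=Y/e^{\mathfrak c}$ that is a cocycle on tuples of diameter at most $R$. We may assume $f$ alternating, since alternation is homotopic to the identity through a formula that uses only the vertices of the given tuple.

The group $L_{\mathfrak b}$ acts on $Y'$ through a product $L'$ of an adjoint semisimple group and a group of translations. So $L'$ has a torsion-free cocompact lattice $\Lambda$ [B]. Take a $\Lambda$-invariant triangulation of $Y'$ whose stars have diameter less than $1/4$. Take a $\Lambda$-invariant Lipschitz partition of unity $(\phi_v)$ compactly supported in the open stars, and put $\mu_x=\sum_v\phi_v(x)\delta_v$.

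There is a fixed $r\in(0,1/4)$ such that, for a tuple of diameter at most $r$, all vertices occurring in the measures $\mu_{x_i}$ span a simplex. As $k>\dim Y'$, we get $\mu^*f=0$ on such tuples. So $f=-\delta h_\mu f$ there. Averaging over $\Lambda\backslash L'$ gives an invariant primitive $b_1$ on tuples of diameter at most $r$, with $\|b_1\|_{\rm Lip}\le C\|f\|_{\rm Lip}$.

Let $\mathrm{Sd}$ be barycentric subdivision of tuples, and let $h$ be the usual homotopy, with $1-\mathrm{Sd}=\partial h+h\partial$. Both are fixed linear combinations of tuples of barycenters of subtuples. These tuples depend equivariantly and $1$-Lipschitzly on the original one. Neither operator increases diameters, and in degrees at most $k$ the operator $\mathrm{Sd}$ shrinks them by the factor $k/(k+1)$.

Choose $m\le C\log 2R$ such that $\mathrm{Sd}^m$ shrinks diameter $R$ to at most $r$. Then $b=b_1\circ\mathrm{Sd}^m+\sum_{i<m}f\circ h\circ\mathrm{Sd}^i$ is a primitive on tuples of diameter at most $R$. Its norm is at most $C^m\|f\|_{\rm Lip}$. ∎

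For a set $\mathcal S$ of subspaces, put $w_{\mathcal S}=\min_{\mathfrak c\in\mathcal S}w_{\mathfrak c}$, with $w_\emptyset=\infty$.

**Lemma 3.3.** *There is a constant $K$ such that the following hold for cochains $f$ of degree $k>\dim Y+m$.*

(a) *Let $\dim\mathfrak c\le m$, and let $\mathcal S$ consist of proper subspaces of $\mathfrak c$. Suppose $\delta f=0$ on $\{w_{\mathfrak c}\le KR\}$ and $f=0$ on $\{w_{\mathcal S}\le KR\}$. Then some controlled $b$ satisfies $\delta b=f$ on $\{w_{\mathfrak c}\le R\}$ and $b=0$ on $\{w_{\mathcal S}\le R\}$.*

(b) *Let $\mathcal S$ consist of subspaces of dimension at most $m$. If $\delta f=0$ on $\{w_{\mathcal S}\le KR\}$, then $f=\delta b$ on $\{w_{\mathcal S}\le R\}$ for some controlled $b$.*

*Proof.* We use induction on $m$, enlarging $K$ at each of the finitely many steps.

For (a), Lemma 3.2 gives a primitive $b_1$ on $\{w_{\mathfrak c}\le KR\}$. If $\mathcal S$ is empty, we are done. Otherwise $b_1$ is a cocycle on the smaller set $\{w_{\mathcal S}\le KR\}$. By (b) for $m-1$, it equals $\delta e$ on $\{w_{\mathcal S}\le R\}$. Take $b=b_1-\delta e$.

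For (b), we also use induction on $|\mathcal S|$. We may discard members of $\mathcal S$ that are contained in others. Pick $\mathfrak c\in\mathcal S$, and put
$$\mathcal S'=\mathcal S\setminus\{\mathfrak c\},\qquad \mathcal S''=\{\mathfrak c\cap\mathfrak c':\mathfrak c'\in\mathcal S'\}.$$
After subtracting a controlled coboundary, $f$ vanishes on $\{w_{\mathcal S'}\le K'R\}$, where $K'$ is as large as we need. This set contains $\{w_{\mathcal S''}\le K'R\}$. By (a), there is a controlled $b$ with $\delta b=f$ on $\{w_{\mathfrak c}\le 2C_0R\}$ and $b=0$ on $\{w_{\mathcal S''}\le2C_0R\}$.

Multiply $b$ by a $1$-Lipschitz function of $w_{\mathfrak c}$ that equals $1$ on $[0,R]$ and $0$ on $[2R,\infty)$. By (3.3), the product vanishes on $\{w_{\mathcal S'}\le R\}$. So it is a primitive of $f$ both there and on $\{w_{\mathfrak c}\le R\}$. ∎

### Passing from one parallel set to all of them

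A thin tuple that is long in all directions of $\mathfrak b$ determines its parallel set in a stable way.

**Lemma 3.4.** *There are constants $K_0\ge1$ and $\eta_0>0$ with the following property. Let $\mathfrak b,\mathfrak b'\in\mathcal B$ with $\dim\mathfrak b'\le\dim\mathfrak b$. Let $\sigma=(x_i)$ and $\sigma'=(x_i')$ be tuples in $Y_{\mathfrak b}$ and $Y_{\mathfrak b'}$ such that*
$$w_{\mathfrak b}(\sigma)\le R,\qquad w_{\mathfrak b'}(\sigma')\le R,\qquad w_{\mathfrak c}(\sigma)\ge K_0R\ \text{ for all }\mathfrak c\in\mathcal B,\ \mathfrak c\subsetneq\mathfrak b.$$
*If $g\in G$ and $\eta=d(g\sigma,\sigma')\le\eta_0$, then some $h\in G$ satisfies $h\mathfrak b=\mathfrak b'$ and $d(h\sigma,\sigma')\le C\eta$.*

*Proof.* Translating by $L_{\mathfrak b}$ and $L_{\mathfrak b'}$, we may assume $x_0=x_0'=o$. Let $t_i\in\mathfrak b$ and $t_i'\in\mathfrak b'$ be the Euclidean coordinates of $x_i$ and $x'_i$. Then $d(x_i,e^{t_i}o)\le R$ and $d(x'_i,e^{t'_i}o)\le R$.

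Write $\operatorname{osc}$ for the maximum minus the minimum over $i$. If $\lambda\ne\lambda'$ are weights of $\mathfrak b$ on $\mathfrak g$, then $\mathfrak c=\ker(\lambda-\lambda')$ belongs to $\mathcal B$, and $w_{\mathfrak c}(\sigma)\le R+C\operatorname{osc}(\lambda-\lambda')(t_i)$. So, for $K_0$ large,
$$\operatorname{osc}\,(\lambda-\lambda')(t_i)\ge18R.\tag{3.5}$$

*Step 1: most blocks of $g$ are small.* Let $p_\lambda$ and $p'_\mu$ be the projections onto the weight spaces of $\mathfrak b$ and $\mathfrak b'$. They are orthogonal at every $x_i$ and every $x_i'$, respectively. Put
$$E=p'_\mu\, g\,p_\lambda,\qquad F=p_\lambda\, g^{-1}p'_\mu.$$
Let $|E|_i$ be the operator norm from $|\cdot|_{x_i}$ to $|\cdot|_{x_i'}$, and let $|F|_i$ be the operator norm in the opposite direction. The map $g$ is an isometry between these two norms up to a factor $e^{\pm\eta}$. So its adjoint is within $C\eta$ of $g^{-1}$, and
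$$\big||E|_i-|F|_i\big|\le C\eta.$$

Put $s_i=\lambda(t_i)-\mu(t_i')$. By (3.1), up to factors between $e^{-2R}$ and $e^{2R}$, we have $|E|_i=e^{s_i}|E|_0$ and $|F|_i=e^{-s_i}|F|_0$.

Suppose $\operatorname{osc}s_i\ge9R$. If $E\ne0$ and $i$ maximizes $|E|_i$, then $s_i\ge\max s-4R\ge\min s+5R$. Hence $|F|_i\le e^{-1}\max_j|F|_j$, and so
$$\max_j|E|_j\le e^{-1}\max_j|F|_j+C\eta.$$
The same inequality holds with $E$ and $F$ exchanged. Therefore $\max_j|E|_j\le C\eta$.

By (3.5), for each $\mu$ at most one $\lambda$ has $\operatorname{osc}s_i<9R$. Call it $\lambda_\mu$, and put $\lambda_\mu=0$ if there is none.

*Step 2: correcting $g$.* Fix, once and for all, an element $Z\in\mathfrak b$ on which the weights take distinct values. Put $D=\sum_\mu\lambda_\mu(Z)p'_\mu$. Write $\|\cdot\|=\max_i|\cdot|_{x_i'}$, both for vectors and for operators. Since
$$g\circ\operatorname{ad}Z-D\circ g=\sum_{\lambda,\mu}\big(\lambda(Z)-\lambda_\mu(Z)\big)\,p'_\mu\, g\,p_\lambda,$$
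Step 1 gives $\|\operatorname{ad}(gZ)-D\|\le C\eta$.

There are only finitely many possible operators $D$, and $x_0'=o$. So $D\in\operatorname{ad}\mathfrak g$ if $\eta_0$ is small. By $(*)$, $D=\operatorname{ad}Z'$ with $Z'\in\mathfrak b'$, and $\|gZ-Z'\|\le C\eta$.

The splitting $\mathfrak g=\operatorname{im}D\oplus\ker D$ is orthogonal at each $x_i'$. The inverse of $D$ on $\operatorname{im}D$ has norm at most $C$, and $\|[V,V']\|\le C\|V\|\|V'\|$. So the inverse function theorem applies, with uniform constants, to the map $(u,v)\mapsto e^u(Z'+v)$ on $\operatorname{im}D\times\ker D$. It gives
$$gZ=e^u(Z'+v),\qquad\|u\|,\|v\|\le C\eta.$$

Now $\operatorname{ad}v=\operatorname{ad}(e^{-u}gZ)-D$ is a difference of commuting diagonalizable operators whose eigenvalues lie in a fixed finite set. Hence $v=0$ if $\eta_0$ is small.

Put $h=e^{-u}g$. Then $hZ=Z'$, and $d(h\sigma,\sigma')\le C\eta$ by (3.1). For $V\in\mathfrak b$, the operator $\operatorname{ad}V$ is a polynomial in $\operatorname{ad}Z$, so $\operatorname{ad}(hV)$ is a polynomial in $D$. By $(*)$ we get $h\mathfrak b\subset\mathfrak b'$. Equality follows by comparing dimensions. ∎

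**Proposition 3.5.** *Let $c$ be a $G$-invariant Lipschitz cocycle on $X$ of degree $n>\dim X$. For every $R\ge1$ there is a controlled $G$-invariant cochain $b$ such that $c=\delta b$ on all $R$-thin tuples.*

*Proof.* List representatives $\mathfrak b_1,\mathfrak b_2,\dots$ of the $G$-conjugacy classes in $\mathcal B$ in order of non-decreasing dimension. Let $\Theta_j(R)$ be the set of tuples that are $(\mathfrak b_i,R)$-thin for some $i\le j$. We prove the statement for $\Theta_j(R)$, for all $R$, by induction on $j$.

Subtracting a controlled coboundary, we may assume that $c=0$ on $\Theta_{j-1}(KK_0R)$. Put $\mathfrak b=\mathfrak b_j$ and $\mathcal S=\{\mathfrak c\in\mathcal B:\mathfrak c\subsetneq\mathfrak b\}$. Since $Y_{\mathfrak b}\subset Y_{\mathfrak c}$ for $\mathfrak c\in\mathcal S$, the restriction of $c$ to $Y_{\mathfrak b}$ vanishes on $\{w_{\mathcal S}\le KK_0R\}$. By (3.2) and Lemma 3.3(a), there is a controlled cochain $b$ on $Y_{\mathfrak b}$ with
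$$\delta b=c\ \text{ on }\{w_{\mathfrak b}\le R\},\qquad b=0\ \text{ on }\{w_{\mathcal S}\le K_0R\}.$$
The normalizer $N_G(\mathfrak b)$ permutes $\mathcal S$ and contains $L_{\mathfrak b}$ with finite index. By averaging, we make $b$ invariant under $N_G(\mathfrak b)$.

A *presentation* of $\tau\in\Theta_j(R)$ is an equality $\tau=g\sigma$, where $\sigma$ lies in $Y_{\mathfrak b_i}$, $w_{\mathfrak b_i}(\sigma)\le R$ and $i\le j$. Its *value* is $b(\sigma)$ if $i=j$, and $0$ otherwise. We claim that presentations of two tuples at distance $\eta$ have values differing by at most $C\eta\|b\|_{\rm Lip}$.

This is clear if $\eta>\eta_0$, or if both values are zero. Otherwise one of the two presentations has $i=j$ and $w_{\mathcal S}(\sigma)>K_0R$. Lemma 3.4 then shows that the other one, say $g'\sigma'$, also has $i=j$. It also gives $h\in N_G(\mathfrak b)$ with $d(h\sigma,\sigma')\le C\eta$. This proves the claim.

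The values therefore define a $G$-invariant function $\tilde b$ on $\Theta_j(R)$, with Lipschitz constant at most $\ell=C\|b\|_{\rm Lip}$. It satisfies $\delta\tilde b=c$ on $\Theta_j(R)$. The formula
$$\tau\longmapsto\min\Big(\|b\|_\infty,\ \inf_{\tau'\in\Theta_j(R)}\big(\tilde b(\tau')+\ell\, d(\tau,\tau')\big)\Big)$$
extends it to a controlled invariant cochain on $X$. ∎

### Subdividing into almost thin simplices

Put $T_{\mathfrak b}(\rho)=\{x\in Y_{\mathfrak b}:d(x,e^{\mathfrak b}o)\le\rho\}$. Tuples in this set are $2\rho$-thin. A *$(\rho,\varepsilon)$-tube* is the open $\varepsilon$-neighborhood in $X$ of a set $gT_{\mathfrak b}(\rho)$, with $g\in G$ and $\mathfrak b\in\mathcal B$. Tubes are convex. We always assume $\rho\ge1$ and $\varepsilon\ge e^{-\rho}$.

Fix positive roots, with corresponding minimal parabolic subgroup $B$ and nilradical $\mathfrak u$. Call a tube *vertical* if one can take $g\in B$.

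**Lemma 3.6.** *Every $(\rho,\varepsilon)$-tube is covered by at most $C$ vertical $(C\rho,C\varepsilon)$-tubes.*

*Proof.* By the Bruhat decomposition, it suffices to cover the image of a vertical tube under $s$. Here $s$ represents the reflection in a simple root $\alpha$, fixes $o$, and centralizes $\ker\alpha$.

Let $U_{\pm\alpha}=\exp(\mathfrak g_{\pm\alpha}+\mathfrak g_{\pm2\alpha})$. Then $sB\subset BsU_\alpha$, and $sT_{\mathfrak b}(\rho)=T_{s\mathfrak b}(\rho)$. Every non-trivial element of $U_\alpha$ is conjugate under $e^{\mathfrak a}$ into a fixed compact subset of $U_\alpha\setminus\{1\}$. So it suffices to cover $su\,e^{t_0}T_{\mathfrak b}(\rho)$, for $u$ in this compact set and $t_0\in\mathfrak a$. The Bruhat decomposition in rank one gives $su=b\bar u$, with $b\in B$ and $\bar u$ in a fixed compact subset of $U_{-\alpha}$.

A point $x\in e^{t_0}T_{\mathfrak b}(\rho)$ is within $\rho$ of $e^to$ for some $t\in t_0+\mathfrak b$. There are three cases.

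- If $\alpha(t)\ge2\rho$, then $|\log u|_x\le Ce^{-\rho}$. By (3.1), $sux$ is within $Ce^{-\rho}$ of $sx\in e^{st_0}T_{s\mathfrak b}(\rho)$.
- If $\alpha(t)\le-2\rho$, then likewise $sux=b\bar ux$ is within $Ce^{-\rho}$ of $bx\in be^{t_0}T_{\mathfrak b}(\rho)$.
- If $|\alpha(t)|\le2\rho$, put $\mathfrak c=\mathfrak b\cap\ker\alpha$. Fix $t_1\in t_0+\mathfrak b$ with $|\alpha(t_1)|\le2\rho$, independently of $x$. Then $x\in e^{t_1}T_{\mathfrak c}(C\rho)$. The element $su$ centralizes $\mathfrak c$ and moves $e^{t_1}o$ by at most $C\rho$. So $sux\in e^{t_1}T_{\mathfrak c}(C\rho)$, for a larger $C$.

Thus three vertical tubes suffice for one simple reflection. ∎

For a family $\mathcal U$ of sets, let $C_*(\mathcal U)$ be spanned by the tuples that lie in some member of $\mathcal U$.

**Lemma 3.7.** *For all $m$ and $k$ there is a constant $C'$ with the following property. For every family $\mathcal U_0$ of at most $m$ $(\rho,\varepsilon)$-tubes, there is a family $\mathcal U$ of at most $C'$ $(C'\rho,C'\varepsilon)$-tubes such that every reduced cycle $z\in C_k(\mathcal U_0)$ bounds a chain in $C_{k+1}(\mathcal U)$ of norm at most $C'\|z\|_1$.*

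*Proof.* Fix a unit vector $H$ in the open positive Weyl chamber. Define
$$\varphi_s(e^Ve^to)=e^Ve^{t+sH}o\qquad(V\in\mathfrak u,\ t\in\mathfrak a,\ s\ge0).$$
This is the geodesic flow towards a point at infinity. It is $1$-Lipschitz, commutes with $B$, and preserves each $Y_{\mathfrak b}$.

If $y=e^Ve^to$ is within $\rho$ of $o$, then $|t|\le\rho$ and $|V|_o\le e^{C\rho}$. By (3.1), $\varphi_s(y)$ is within $e^{C\rho-s/C}$ of the flat $e^{\mathfrak a}o=T_{\mathfrak a}(\rho)$. Translating by $e^{\mathfrak b}$, we see that the forward orbit of $T_{\mathfrak b}(\rho)$ lies in the union of $T_{\mathfrak b}(C\rho)$ and the $e^{-\rho}$-neighborhood of that flat. So the forward orbit of a vertical tube is covered by two tubes with comparable parameters. The estimate also shows that every compact set eventually flows into the $\varepsilon$-neighborhood of $e^{\mathfrak a}o$.

Together with Lemma 3.6, this gives a family $\mathcal U$ of the required size with two properties. Each member of $\mathcal U_0$ lies in a member of $\mathcal U$, and each compact subset of $\bigcup\mathcal U_0$ is contractible in $\bigcup\mathcal U$.

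Replacing tuples by straight simplices gives a chain map from $C_*(\mathcal U)$ to the singular complex of $\bigcup\mathcal U$. It is a homology isomorphism for every finite family of open convex sets, by Mayer–Vietoris induction on the number of sets. So $z$ bounds in $C_*(\mathcal U)$.

To bound the norm, call two points equivalent if they lie in the same members of $\mathcal U$, and choose a representative of each class. Replacing points by their representatives is a chain map of $C_*(\mathcal U)$. It is homotopic to the identity through a prism operator of norm at most $k+1$ in degree $k$. Its image is a complex on at most $2^{|\mathcal U|}$ vertices. There are finitely many such complexes, each finite-dimensional in every degree, so they have a common filling constant. ∎

*Proof of Theorem 1.5.* Let $\Lambda<G$ be a torsion-free cocompact lattice. Choose a $\Lambda$-invariant Lipschitz partition of unity $(\phi_\lambda)$ on $X$ with compact supports, and put $\mu_x=\sum_\lambda\phi_\lambda(x)\delta_{\lambda o}$. For a bounded $\Lambda$-invariant cochain $f$ on the orbit $\Lambda o$, let $\operatorname{tr}f$ be the average of $\mu^*f$ over $\Lambda\backslash G$. Then $\operatorname{tr}$ is a cochain map, and $\|\operatorname{tr}f\|_{\rm Lip}\le C\|f\|_\infty$.

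The groups $H^*_{cb}(G)$ are computed by bounded continuous invariant cochains on $X$ [M1, §7.4]. By (3.4), each such cocycle $c$ is cohomologous to $\operatorname{tr}(c|_{\Lambda o})$. So we may assume that $c$ is Lipschitz. In that case $c-\operatorname{tr}(c|_{\Lambda o})$ has an invariant primitive of Lipschitz norm at most $C\|c\|_{\rm Lip}$.

Fix $R\ge1$. We build a $\Lambda$-equivariant chain map $\Pi:C_k(\Lambda o)\to C_k(X)$ for $k\le n$. In degree $0$ it is the inclusion. In higher degrees, choose one tuple $\sigma$ in each orbit, and let $\Pi\sigma$ be a filling of $\Pi\partial\sigma$ given by Lemma 3.7. Inductively, $\|\Pi\sigma\|_1\le C$, and $\Pi\sigma$ is carried by at most $C$ tubes with parameters $(CR,Ce^{-R})$. Coning from the first vertex of $\sigma$ gives, again inductively, an equivariant homotopy of norm at most $C$ between $\Pi$ and the inclusion.

By Proposition 3.5, there is a controlled $b$ such that $c_R=c-\delta b$ vanishes on $2CR$-thin tuples. Every tuple in $\Pi\sigma$ is within $Ce^{-R}$ of such a tuple. Hence
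$$\|c_R\circ\Pi\|_\infty\le(2R)^Ce^{-R}\|c\|_{\rm Lip}.$$
Put $c'=\operatorname{tr}(c_R\circ\Pi)$. The two homotopies above give $c=\delta b'+c'$ with $b'$ controlled and invariant. Fix $R$ so large that $\|c'\|_{\rm Lip}\le\frac12\|c\|_{\rm Lip}$ for every $c$. Repeat the construction with $c'$, and so on. Summing the resulting geometric series gives an invariant Lipschitz primitive of $c$. ∎

## 4. Proof of the Proportionality Principle for the simplicial volume

We return to the notation of Section 2, with $n=\dim X$. Let $H\le G$ be a closed subgroup with finitely many components, and let $\operatorname{Rad}H$ be its amenable radical. Then $H/\operatorname{Rad}H$ lies between $S$ and $\operatorname{Aut}S$, for a group $S$ as in Theorem 1.5, possibly trivial. Let $s(H)$ be the dimension of the symmetric space of $S$.

If $H\le H'$, then $s(H)\le s(H')$, because the Lie algebra of $S$ embeds in that of $S'$. For a parabolic subgroup with Langlands decomposition $P=M_PA_PN_P$, we have $n=s(P)+\dim A_P+\dim N_P$. Therefore
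$$s(P)\le n-2\ \text{ for vertices of }\Delta,\qquad s(P\cap P')\le n-4\ \text{ for edges of }\Delta.\tag{4.1}$$

**Lemma 4.1.** *There is a constant $C$, depending only on $G$, with the following property. If $s(H)<q\le n$, then every bounded continuous $H$-invariant $q$-cocycle $f$ on $X$ has a continuous $H$-invariant primitive of norm at most $C\|f\|_\infty$.*

*Proof.* Put $Q=H/\operatorname{Rad}H$. Both $C_b(X^{*+1})$ and $L^\infty(Q^{*+1})$ are strong resolutions of $\mathbb R$ by relatively injective $H$-modules [M1, §§7.4–7.5]. The inductive construction of comparison maps and homotopies between such resolutions [M1, §7.2] bounds their norms in terms of the degree alone. So it suffices to treat the complex $L^\infty(Q^{*+1})^Q$.

Its cohomology in degree $q$ injects into $H^q_{cb}(S)$, which is zero by Theorem 1.5. The open mapping theorem gives a constant for each $Q$, and only finitely many isomorphism types of $Q$ occur. ∎

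### Cutting along trees

**Proposition 4.2.** *Let a group $\Lambda$ act on a tree $\mathcal T$, and let $\rho:\Lambda\to G$ be a homomorphism. Let $v\mapsto P_v$ be a $\rho$-equivariant assignment of parabolic subgroups to the vertices. Suppose that $s(P_v)<n$ for every vertex, and $s(P_v\cap P_w)<n-2$ for every edge.*

*Let $Z$ be a free $\Lambda$-set, and let $\iota:Z\to X$ be $\rho$-equivariant. Then, for every bounded continuous $G$-invariant $n$-cocycle $\omega$ on $X$, the cocycle $\iota^*\omega$ vanishes on all summable cycles of the coinvariant complex $C_*(Z)_\Lambda$.*

*Proof.* Following [BM], let $A_p$ be spanned by the oriented simplices $\tau=[v_0,\dots,v_p]$ whose vertices are distinct and lie on a geodesic segment of $\mathcal T$. We call these simplices *aligned*.

*Step 1: passing to the tree.* Choose an equivariant map from $Z$ to the vertices of $\mathcal T$. For a tuple $\sigma$ in $Z$, let $V(\sigma)$ consist of the images of its vertices and the branch points of their convex hull.

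The complex of aligned simplices on $V(\sigma)$ is acyclic. Indeed, it is covered by the full simplices on the sets $V(\sigma)\cap[v,w]$, with $v,w\in V(\sigma)$. This cover has the same nerve as the cover of the convex hull by the segments $[v,w]$.

In each degree only finitely many such complexes occur, up to isomorphism. Induction on the degree therefore gives an equivariant augmentation-preserving chain map $\varphi:C_*(Z)\to A_*$, carried by these complexes and bounded in each degree. Composing $\varphi\otimes\iota$ with the Alexander–Whitney diagonal gives a bounded equivariant chain map
$$\Xi:C_*(Z)\to A_*\otimes C_*(X).$$
View $\omega$ as a cochain of bidegree $(0,n)$ that does not depend on the vertex of $\mathcal T$. Then $\omega\circ\Xi=\iota^*\omega$.

*Step 2: raising the degree in the tree.* Let $H_\tau$ be the intersection of the groups $P_v$ over all vertices of the segment spanned by $\tau$. It has finitely many components, and it is contained in $H_{\tau'}$ for each face $\tau'$ of $\tau$.

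Let $D^{p,q}$ consist of the bounded $\Lambda$-invariant functionals $f$ on $A_p\otimes C_q(X)$ such that each $f(\tau;\cdot)$ is continuous and $H_\tau$-invariant. These spaces form a double complex, with differentials $d_{\mathcal T}$ and $\delta$.

The differential $\delta$ is exact in bidegrees $(0,n)$, $(1,n-1)$ and $(2,n-2)$. To see this, apply Lemma 4.1 to one simplex $\tau$ in each orbit. Parabolic subgroups are self-normalizing, so the pointwise stabilizer of $\tau$ maps into $H_\tau$. It has index at most two in the full stabilizer, so averaging with the orientation sign makes the primitive equivariant. The constant of Lemma 4.1 does not depend on $\tau$, so the resulting cochain is bounded.

We can thus solve successively
$$\delta b_0=\omega,\qquad\delta b_1=d_{\mathcal T}b_0,\qquad\delta b_2=d_{\mathcal T}b_1.$$
Then $\Omega=d_{\mathcal T}b_2\in D^{3,n-3}$ is closed for both differentials. Up to sign, it is cohomologous to $\omega$ in the total complex. If $\mathcal T$ is a point, then $\Omega=0$ and we are done. From now on we use only boundedness and $\Lambda$-invariance.

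*Step 3: cutting.* For $\tau\in A_p$ with $p\ge1$, identify the segment spanned by $\tau$ with an interval in $\mathbb Z$. Put
$$\operatorname{cut}_k\tau=\frac1k\sum_{j\in\mathbb Z}\pi_{[j,j+k]}(\tau),$$
where $\pi_I$ is the nearest-point projection onto $I$, and degenerate simplices are zero. All non-zero terms lie in the segment. The definition does not depend on the identification, and $\partial\operatorname{cut}_k=\operatorname{cut}_k\partial$ on $A_3$.

For $p\ge2$, a term is non-zero only if the second vertex of $\tau$ along the segment lies in the interior of $[j,j+k]$. So there are fewer than $k$ non-zero terms. At least $k-\operatorname{diam}\tau$ of them equal $\tau$. Hence, for $p\ge2$,
$$\|\operatorname{cut}_k\tau\|_1\le1,\qquad\|\operatorname{cut}_k\tau-\tau\|_1\le\frac{2\operatorname{diam}\tau}{k}.\tag{4.2}$$

Choose maps $h_p:A_p\to A_{p+1}$, for $p=1,2,3$, such that
$$\partial h_1=1-\operatorname{cut}_1,\qquad\partial h_2=1-h_1\partial,\qquad\partial h_3=1-h_2\partial.$$
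This is possible inside the full simplex on the vertices of each segment, because $\operatorname{cut}_1$ replaces a pair by its edge path, and so $\operatorname{cut}_1\partial=0$ on $A_2$. We make the choices depend only on the isometry type of $\tau$, averaging over the flip when necessary. Then $h_p$ is equivariant, and it is bounded on simplices of diameter at most $k$.

By (4.2), the cochain $e_k=\Omega\circ(h_2\operatorname{cut}_k\otimes1)$ of bidegree $(2,n-3)$ is bounded. It satisfies $\delta e_k=0$ and
$$d_{\mathcal T}e_k=\Omega\circ(h_2\partial\operatorname{cut}_k\otimes1)=\Omega\circ(\operatorname{cut}_k\otimes1).$$
By (4.2) again, these coboundaries are uniformly bounded and converge pointwise to $\Omega$. Their pullbacks under $\Xi$ vanish on every summable cycle. By dominated convergence, so does $\Omega\circ\Xi$, and hence so does $\iota^*\omega$. ∎

*Proof of Theorem 2.1.* We treat each component of $E$ separately. Let $Z$ be its universal cover, with deck group $\Lambda$. Lift the inclusion to a map $\iota:Z\to X$, equivariant for a homomorphism $\rho:\Lambda\to\Gamma$.

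By (A), there is a $\rho$-equivariant map $Z\to\Delta$, and $\dim\Delta\le1$. It lifts to the universal cover $\mathcal T$ of a component of $\Delta$, which is a tree. Each $\rho(\lambda)$ has a unique lift to $\mathcal T$ that makes the map $Z\to\mathcal T$ equivariant. This defines an action of $\Lambda$ on $\mathcal T$.

Assign to each vertex of $\mathcal T$ its image in $\Delta$. By (4.1), Proposition 4.2 applies. Passing to vertices sends summable singular cycles to summable cycles of $C_*(Z)_\Lambda$, and the theorem follows. ∎

### The conclusion of the proof

Suppose first that $\operatorname{rk}_{\mathbb Q}M\le2$. Let $\omega=\mathrm{vol}+\delta f$ be a bounded cocycle as in (B). By (2.1), there is a summable Lipschitz fundamental cycle $c_0$.

The lifted simplices of $c_0$ have bounded diameter, so $f$ is bounded on their faces. Hence $\langle\delta f,c_0\rangle=0$. For the same reason, the straightening of $c_0$ is a smooth summable Lipschitz cycle, and the geodesic homotopy from $c_0$ to it is locally finite. So the straightening is a fundamental cycle. The volume form integrates to $\operatorname{Vol}M$ over such a cycle [LS1, Proposition 4.4]. Thus $\langle\omega,c_0\rangle=\operatorname{Vol}M$.

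Let $c$ be any summable fundamental cycle. Then $c-c_0=\partial u$ for a locally finite chain $u$. Let $u'$ be the finite part of $u$ formed by the simplices that meet the compact set $M\setminus E$. Then
$$c-c_0-\partial u'=\partial(u-u')$$
is a summable cycle in $E$. By Theorem 2.1,
$$\operatorname{Vol}M=\langle\omega,c_0\rangle=\langle\omega,c\rangle\le\|\omega\|_\infty\|c\|_1.$$
Taking the infimum over $\omega$ and $c$ gives $\|M\|\ge\operatorname{Vol}M/v(X)=\|M\|_{\rm Lip}$. The opposite inequality is trivial.

For the remaining case we use the following lemma.

**Lemma 4.3.** *Let $M$ be the interior of any compact $n$-manifold $\overline M$ with non-empty boundary, and let $c$ be a summable fundamental cycle. If $\zeta\in H_n^{\ell^1}(M)$ comes from $H^{\ell^1}_n(\partial\overline M)$, then $\|M\|\le\|[c]-\zeta\|_1$.*

*Proof.* Write a collar at infinity as $\partial\overline M\times[0,\infty)$, and represent $\zeta$ by a summable cycle $z$ at level $0$. Given $\varepsilon>0$, write $z=\sum_{j\ge0}z_j$ with each $z_j$ finite and $\sum_jj\|z_j\|_1\le\varepsilon$. The finite cycles
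$$y_j=\partial(z_0+\dots+z_j)=-\partial\sum_{i>j}z_i$$
satisfy $\sum_j\|y_j\|_1\le(n+1)\varepsilon$.

Move $z_j$ to level $j$, and add the prism over $y_j$ between levels $j$ and $j+1$. The result is a locally finite cycle $\hat z$ with $\|\hat z-z\|_1\le(n^2+n+2)\varepsilon$. It misses an open set, so its class in locally finite homology is zero.

Finite chains are dense in summable ones. So there is a finite chain $u$ with $\|c-z-\partial u\|_1\le\|[c]-\zeta\|_1+\varepsilon$. Now $c-\hat z-\partial u$ is a fundamental cycle, and we let $\varepsilon\to0$. ∎

If $\operatorname{rk}_{\mathbb Q}M\ge3$, then $\partial\overline X$ is simply connected by (A). So $\pi_1(\partial\overline M)\to\pi_1(M)$ is an isomorphism, and every class in $H^{\ell^1}_n(M)$ comes from the boundary. Lemma 4.3 with $\zeta=[c_0]$, where $c_0$ is given by (2.1), yields $\|M\|=0$. This completes the proof of Theorem 1.2. ∎

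## 5. The simplicial volume of products

*Proof of Corollary 1.3.* For closed surfaces the formula is due to Bucher [Bu3]. In general $S_1\times S_2$ has $\mathbb Q$-rank at most two and volume $4\pi^2\chi(S_1)\chi(S_2)$. So the formula follows from Theorem 1.2. ∎

*Proof of Theorem 1.4.* Let $S$ be a once-punctured hyperbolic torus, and let $\Sigma$ be a closed hyperbolic surface of genus two. Put
$$F_0=S\times\Sigma,\qquad F_1=\dots=F_k=S\times S.$$
Let $F$ be the connected sum of $F_0,\dots,F_k$, formed by removing one ball $D_j$ from each summand. Give it a metric that agrees with the given ones outside a compact set. Set
$$M=S\times F,\qquad N=\Sigma\times F.$$
These manifolds are complete, have finite volume, and have isometric universal covers. Moreover $\operatorname{Vol}N=2\operatorname{Vol}M$.

*Lower bounds.* Pinch $F$ onto the wedge $W=\bigvee_jF_j$. Sending the unwanted summands properly onto a ray, we obtain a proper map $F\to F_0$ of degree $1$ and a proper map $F\to F_1$ of degree $k$. By Theorem 1.2, $a=\|S\times S\times\Sigma\|$ is positive. Hence
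$$\|M\|\ge a,\qquad\|N\|\ge ka.$$

*Upper bounds.* Fix summable fundamental cycles $c_S$ of $S$ and $c_j$ of $F_j$. The tails of the $c_j$ lie in the ends of $F$. Their boundaries together represent the boundary of the compact core of $F$, up to sign. So a finite chain completes them to a summable fundamental cycle $c_F$ of $F$. Products of summable fundamental cycles are summable fundamental cycles, and therefore $\|N\|<\infty$.

The image of $c_F$ in $W$ differs from $\sum_jc_j$ by a finite cycle, which bounds because $H_4(W)=0$. The pinch map is an isomorphism on fundamental groups. Thus, in $H_6^{\ell^1}(M)$,
$$[c_S\times c_F]=\sum_{j=0}^k(i_j)_*[c_S\times c_j],$$
where $i_j:\pi_1(S\times F_j)\to\pi_1(M)$ is the inclusion.

Let $j\ge1$. The boundary of $\overline M=\overline S\times\overline F$ contains
$$\partial(\overline S\times\overline F_j)\setminus(\partial\overline S\times D_j).$$
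This is the complement of a neighborhood of a circle in a $5$-manifold, so it has the same fundamental group as $\partial(\overline S\times\overline F_j)$. That group maps isomorphically onto $\pi_1(S\times F_j)$, because $S\times F_j$ has $\mathbb Q$-rank three. So $i_j$ factors through $\pi_1(\partial\overline M)$.

All terms with $j\ge1$ therefore come from the boundary, and Lemma 4.3 gives
$$\|M\|\le\|c_S\times c_0\|_1.$$
This bound does not depend on $k$, whereas $\|N\|\ge ka$. Taking $k$ large proves the theorem. ∎
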